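\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newcommand{\repname}{}
\newtheorem*{innerrep}{\repname}
\newenvironment{repthm}[1]
  {\renewcommand{\repname}{Theorem \ref{#1}}\begin{innerrep}}{\end{innerrep}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qst}[thm]{Question}

\newcommand{\ZF}{\textnormal{ZF}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ke}{<_{\Bbbk}}
\newcommand{\ulim}{\textnormal{-}\lim}

\begin{document}
\title{Rigid sets and the inconsistency of Berkeley cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove in ZF that there are no Berkeley cardinals. In fact, every set belongs
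to a transitive set whose only elementary self-embedding is the identity. Such a
set is obtained by naming countably many ordinals in a rank initial segment of
the universe. The proof applies Goldberg's choiceless theory of the Ketonen order
to a sequence of ultrafilters that encodes its own Ketonen ranks.
\end{abstract}

\section{Introduction}

\subsection{Berkeley cardinals}

Call a transitive set \textit{rigid} if the identity is its only elementary
self-embedding. The best known limitation on large cardinal axioms is a rigidity
theorem \cite{Kunen}:

\begin{thm*}[Kunen]
If the Axiom of Choice holds, then \(V_{\alpha+2}\) is rigid for every ordinal
\(\alpha\).
\end{thm*}

In particular, the Axiom of Choice rules out \textit{Reinhardt cardinals}, the
critical points of elementary embeddings \(j:V\to V\). When choice is dropped,
Reinhardt cardinals become the first step of a hierarchy, which was mapped out
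by Bagaria, Koellner, and Woodin \cite{BKW}. It continues with the super
Reinhardt and totally Reinhardt cardinals. Its upper part consists of the
Berkeley cardinals and their strengthenings, the club Berkeley and limit club
Berkeley cardinals.

A cardinal \(\delta\) is \textit{Berkeley} if for every transitive set \(M\) with
\(\delta\in M\) and every \(\alpha<\delta\), there is an elementary embedding
\(j:M\to M\) with \(\alpha<\crit(j)<\delta\). Woodin introduced this notion over
thirty years ago as a candidate for a large cardinal axiom that ZF alone could
refute.

Earlier negative results need some choice. For example, if the least Berkeley
cardinal has cofinality \(\gamma\), then \(\gamma\)-DC fails \cite{BKW,CutoloDC}.
Blue and Goldberg \cite{BlueGoldberg} showed in ZFC that a related notion, that
of a cover exacting cardinal, cannot occur above an extendible cardinal. In ZF,
the consistency of Berkeley cardinals has remained an open
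problem.\footnote{A preprint of McCallum \cite{McCallum} announces a refutation
of Reinhardt cardinals in ZF. We have not verified it and make no use of it.
Later work, such as \cite{Osinski}, continues to treat even the case of Berkeley
cardinals as open.}

Meanwhile, a structure theory for these axioms has developed. Building on work of
Cutolo \cite{Cutolo} and Asper\'o \cite{Aspero}, Goldberg \cite{Even,Goldberg}
showed that they constrain the ultrafilters on ordinals in much the same way as
the Axiom of Determinacy does, and he suggested that this theory might bear on
the consistency problem. We show here that it does.

\subsection{Main results}

\begin{repthm}{thm:berkeley}
\textnormal{(ZF)} Every set belongs to a rigid transitive set. In particular,
there are no Berkeley cardinals.
\end{repthm}

It follows that club Berkeley and limit club Berkeley cardinals are inconsistent
with ZF as well. The rigid sets are supplied by the following choiceless form of
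Kunen's theorem.

\begin{repthm}{thm:rigid}
\textnormal{(ZF)} For arbitrarily large limit ordinals \(\gamma\), there is an
\(\omega\)-sequence of ordinals \(s\in V_\gamma\) such that the identity is the
only elementary embedding \(j:V_\gamma\to V_\gamma\) with \(j(s)=s\).
\end{repthm}

The proof ends as Suzuki's undefinability theorem \cite{Suzuki} does: we find an
embedding whose critical point is definable from parameters that it fixes. The
usual obstacle to such an argument is that an embedding
\(x:V_\delta\to V_\delta\) cannot see any collection \(\mathcal K\) of embeddings
to which it belongs.

Suppose for the moment that \(\delta\) is the critical point of a sufficiently
strong embedding \(i\). Then \(i(x)\) extends \(x\) to a much higher rank, and we
would like \(i(x)\) to fix \(\mathcal K\) whenever \(x\in\mathcal K\). Now
\(i(x)\) fixes an ordinal \(\xi\) exactly when \(x\) is the identity almost
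everywhere with respect to the ultrafilter derived from \(i\) using \(\xi\). By a
lemma of Goldberg, an embedding that fixes \(\delta\) fixes this ultrafilter as
soon as it fixes one more ordinal, the Ketonen rank of the ultrafilter. That
ordinal yields a new derived ultrafilter, which has a rank of its own, and so on.
After \(\omega\) steps these requirements close off, and they define a collection
\(\mathcal K\) that is fixed by \(i(x)\) for each of its members \(x\). Such a
collection must be empty, but a Berkeley cardinal below \(\delta\) would provide
a member of it.

A Berkeley cardinal does not directly provide an embedding \(i\) with critical
point above it. The second idea of the proof is to use in its place two
embeddings that agree on a long initial segment of the ordinals, so that their
effects on the critical point of \(x\) cancel.

As an application, we remove the Axiom of Choice from a basic fact about
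Vop\v{e}nka's principle.

\begin{repthm}{thm:vopenka}
\textnormal{(ZF)} Vop\v{e}nka's principle for finite signatures implies
Vop\v{e}nka's principle for all signatures.
\end{repthm}

We do not refute Reinhardt, super Reinhardt, or totally Reinhardt cardinals. A
Reinhardt cardinal yields embeddings fixing any given \textit{finite} set of
ordinals, and our argument needs a countable set. We return to this gap in
Section \ref{section:questions}.

\section{Ultrafilters}

The results of this section are known. Lemma \ref{lma:basic} is folklore, and the
rest is the special case for ultrafilters of Goldberg's work in \cite{Goldberg}.
We give the proofs so that the reader can confirm that no choice is used.

\subsection{Conventions}

We work in ZF. The identity counts as an elementary embedding, and any other
elementary embedding is called \textit{nontrivial}. We write \(\Fix(j)\) for the
set of ordinals fixed by \(j\) and \(\crit(j)\) for the least ordinal moved by
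\(j\).

Suppose \(\gamma>\omega\) is a limit ordinal. Then \(V_\gamma\) correctly computes
the sets \(V_\alpha\) for \(\alpha<\gamma\), the satisfaction relations of the
structures it contains, and the elementary embeddings between them. If
\(j:V_\gamma\to V_{\gamma'}\) is elementary and \(s\in V_\gamma\) is an
\(\omega\)-sequence, then \(j(s)=\langle j(s(n)):n<\omega\rangle\). Thus \(j\)
fixes \(s\) if and only if it fixes every term of \(s\).

\begin{lma}\label{lma:basic}
Suppose \(\gamma>\omega\) is a limit ordinal and \(j:V_\gamma\to V_\gamma\) is a
nontrivial elementary embedding. Then \(j\) moves an ordinal, and
\(V_{\crit(j)}\vDash\ZF\).
\end{lma}
\begin{proof}
Suppose \(j\) fixes every ordinal below \(\alpha\leq\gamma\). We show by induction
on rank that \(j\) fixes every \(y\in V_\alpha\). If \(y\) has rank \(\beta\),
then so does \(j(y)\). For \(z\in V_\beta\), we have \(j(z)=z\), so \(z\in j(y)\)
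if and only if \(z\in y\). Hence \(j(y)=y\).

It follows that \(\kappa=\crit(j)\) exists and that \(j\) is the identity on
\(V_\kappa\). Clearly \(\kappa\) is a limit ordinal greater than \(\omega\). If
\(a\in V_\kappa\) and \(f:a\to\kappa\), then \(j(f)=f\). So the range of \(j(f)\)
is bounded in \(j(\kappa)\), and therefore the range of \(f\) is bounded in
\(\kappa\). Thus \(V_\kappa\) satisfies Replacement, and the other axioms are
immediate.
\end{proof}

\subsection{The Ketonen order}

Let \(U\) be an ultrafilter on an ordinal \(\delta\), possibly principal. For
ordinal-valued functions \(f\) and \(g\) defined on sets in \(U\), write
\(f<_U g\) if \(\{\alpha: f(\alpha)<g(\alpha)\}\in U\). We say \(U\) is
\textit{wellfounded} if for every ordinal \(\nu\), every nonempty set of
functions from \(\delta\) to \(\nu\) has a \(<_U\)-minimal element. In this case
\([f]_U\) denotes the ordertype of the \(<_U\)-predecessors of \(f\) modulo
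\(U\), so that \(f<_U g\) implies \([f]_U<[g]_U\).

Let \(\mathscr U(\delta)\) be the set of wellfounded ultrafilters on \(\delta\).
For \(\beta\leq\delta\), let \(\mathscr U(\delta,\beta)\) be the set of
\(U\in\mathscr U(\delta)\) that concentrate on \(\beta\), meaning that
\(\beta\in U\).

Given an ultrafilter \(W\) on \(\delta\), a set \(I\in W\), and a sequence
\(\langle U_\alpha:\alpha\in I\rangle\) of ultrafilters on \(\delta\), we form
the ultrafilter
\[
W\ulim_{\alpha\in I}U_\alpha
=\{A\subseteq\delta:\{\alpha\in I: A\in U_\alpha\}\in W\}.
\]

\begin{lma}\label{lma:limit}
If \(W\) and all the \(U_\alpha\) are wellfounded, then so is
\(U=W\ulim_{\alpha\in I}U_\alpha\).
\end{lma}
\begin{proof}
Assign to each ordinal-valued function \(f\) on \(\delta\) the ordinal
\([\alpha\mapsto [f]_{U_\alpha}]_W\). If \(f<_U g\), then \(f<_{U_\alpha}g\) for
\(W\)-almost all \(\alpha\), so \(f\) is assigned a smaller ordinal than \(g\).
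\end{proof}

The \textit{Ketonen order} on \(\mathscr U(\delta)\) is defined as follows:
\(U\ke W\) if there are \(I\in W\) and a sequence
\(\langle U_\alpha:\alpha\in I\rangle\) such that
\(U_\alpha\in\mathscr U(\delta,\alpha)\) for all \(\alpha\in I\) and
\(U=W\ulim_{\alpha\in I}U_\alpha\). We call such a sequence a \textit{witness}.
The restriction of a witness to any set in \(W\) is again a witness.

\begin{thm}[Goldberg]\label{thm:ketonen}
The Ketonen order on \(\mathscr U(\delta)\) is wellfounded.
\end{thm}
\begin{proof}
Each set \(\mathscr U(\delta,\beta)\) is closed downwards under \(\ke\). Indeed,
if \(\beta\in W\) and \(\langle U_\alpha:\alpha\in I\rangle\) witnesses
\(U\ke W\), then \(\beta\in U_\alpha\) for all \(\alpha\in I\cap\beta\), so
\(\beta\in U\).

We show by induction on \(\beta\leq\delta\) that \(\ke\) is wellfounded on
\(\mathscr U(\delta,\beta)\). For \(\alpha<\beta\), let \(\rho_\alpha\) be the
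rank function of \(\ke\) on \(\mathscr U(\delta,\alpha)\). Fix
\(W\in\mathscr U(\delta,\beta)\). For \(U\ke W\), let \(\rho(U)\) be the least
value of
\[
[\alpha\mapsto\rho_\alpha(U_\alpha)]_W
\]
as \(\langle U_\alpha:\alpha\in I\rangle\) ranges over the witnesses to
\(U\ke W\) with \(I\subseteq\beta\).

We claim that if \(Z\ke U\ke W\), then \(Z\ke W\) and \(\rho(Z)<\rho(U)\). Let
\(\langle U_\alpha:\alpha\in I\rangle\) attain the value \(\rho(U)\), and let
\(\langle Z_\nu:\nu\in J\rangle\) witness \(Z\ke U\). Since \(J\in U\), the set
\(I'=\{\alpha\in I: J\in U_\alpha\}\) belongs to \(W\). For \(\alpha\in I'\), let
\[
Z'_\alpha=U_\alpha\ulim_{\nu\in J}Z_\nu.
\]
This ultrafilter is wellfounded by Lemma \ref{lma:limit}, and by definition
\(Z'_\alpha\ke U_\alpha\). Hence \(Z'_\alpha\in\mathscr U(\delta,\alpha)\) and
\(\rho_\alpha(Z'_\alpha)<\rho_\alpha(U_\alpha)\). Given \(A\subseteq\delta\), set
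\(B=\{\nu\in J: A\in Z_\nu\}\). Then
\[
A\in Z\iff B\in U\iff\{\alpha\in I': B\in U_\alpha\}\in W
\iff\{\alpha\in I': A\in Z'_\alpha\}\in W.
\]
So \(\langle Z'_\alpha:\alpha\in I'\rangle\) witnesses \(Z\ke W\) and shows that
\(\rho(Z)<\rho(U)\).

Now suppose \(W\in X\subseteq\mathscr U(\delta,\beta)\). If \(W\) is not
\(\ke\)-minimal in \(X\), take \(U\in X\) with \(U\ke W\) and \(\rho(U)\) least.
By the claim, \(U\) is \(\ke\)-minimal in \(X\). Since \(W\) was arbitrary, this
completes the induction.
\end{proof}

Let \(R_\delta\) be the rank function of the Ketonen order on
\(\mathscr U(\delta)\). We write \(|U|\) for \(R_\delta(U)\) and call it the
\textit{Ketonen rank} of \(U\).

\subsection{Derived ultrafilters and fixed points}

\begin{defn}
A limit ordinal \(\gamma>\omega\) is \textit{correct} if \(R_\delta\in V_\gamma\)
for all \(\delta<\gamma\), and the two formulas ``\(U\) is a wellfounded
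ultrafilter on \(\delta\)'' and ``\(R=R_\delta\)'' are absolute between
\(V_\gamma\) and \(V\).
\end{defn}

Correctness is a first-order property, and by the reflection theorem there is a
proper class of correct ordinals. If \(\gamma\) and \(\gamma'\) are correct,
\(j:V_\gamma\to V_{\gamma'}\) is elementary, and \(\delta<\gamma\), then
\(j(R_\delta)=R_{j(\delta)}\). Therefore for all \(U\in\mathscr U(\delta)\),
\begin{equation}\label{eq:rank}
j(U)\in\mathscr U(j(\delta))\quad\text{and}\quad |j(U)|=j(|U|).
\end{equation}

For \(\xi<j(\delta)\), the \textit{ultrafilter on \(\delta\) derived from \(j\)
using \(\xi\)} is \(\{A\subseteq\delta:\xi\in j(A)\}\).

\begin{lma}\label{lma:derived}
Suppose \(\gamma\) is correct, \(j:V_\gamma\to V_{\gamma'}\) is elementary,
\(\delta<\gamma\), and \(\xi<j(\delta)\). Then the ultrafilter \(D\) on
\(\delta\) derived from \(j\) using \(\xi\) is wellfounded.
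\end{lma}
\begin{proof}
If \(\nu<\gamma\) and \(f,g:\delta\to\nu\), then \(f<_D g\) if and only if
\(j(f)(\xi)<j(g)(\xi)\). So every nonempty set of functions from \(\delta\) to
\(\nu\) has a \(<_D\)-minimal element. Since \(D\in V_\gamma\), this shows that
\(V_\gamma\) satisfies that \(D\) is wellfounded. By correctness, \(D\) is
wellfounded.
\end{proof}

The next lemma, from Section 4.1 of \cite{Goldberg}, allows a single ordinal to
stand in for an ultrafilter. The statement about \(\Fix(j)\) is implicit in the
proof given there; see also \cite{Continuum}.

\begin{lma}[Goldberg]\label{lma:fix}
Suppose \(\gamma\) is correct, \(\delta<\gamma\), and
\(U\in\mathscr U(\delta)\). If \(j:V_\gamma\to V_\gamma\) is an elementary
embedding that fixes \(\delta\) and \(|U|\), then \(j(U)=U\) and
\(\Fix(j)\cap\delta\in U\).
\end{lma}
\begin{proof}
Let \(W=j(U)\). By \eqref{eq:rank}, \(W\in\mathscr U(\delta)\) and \(|W|=|U|\).
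Let \(I=\{\alpha<\delta:\alpha<j(\alpha)\}\), and assume towards a contradiction
that \(I\in W\). For \(\alpha\in I\), let \(D_\alpha\) be the ultrafilter on
\(\delta\) derived from \(j\) using \(\alpha\). It is wellfounded by Lemma
\ref{lma:derived}, and it concentrates on \(\alpha\) because
\(\alpha\in j(\alpha)\). For \(A\subseteq\delta\),
\[
A\in U\iff j(A)\cap I\in W\iff\{\alpha\in I: A\in D_\alpha\}\in W.
\]
Thus \(U\ke W\), which is impossible since \(|U|=|W|\).

Therefore \(F=\Fix(j)\cap\delta\) belongs to \(W\). For \(A\subseteq\delta\), we
have \(j(A)\cap F=A\cap F\), and so \(A\in U\) if and only if \(A\in W\). Hence
\(U=W\) and \(F\in U\).
\end{proof}

\section{Rigidity}

By a \textit{marked rank} we mean a pair \((\gamma,s)\) where \(\gamma>\omega\)
is a limit ordinal and \(s\in V_\gamma\) is an \(\omega\)-sequence of ordinals.
For \(\eta<\gamma\), we say \((\gamma,s)\) is \textit{rigid below \(\eta\)} if
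every elementary \(j:V_\gamma\to V_\gamma\) with \(j(s)=s\) fixes all ordinals
less than \(\eta\). We say \((\gamma,s)\) is \textit{rigid} if every such \(j\)
is the identity.

\subsection{Pairs of embeddings}

\begin{defn}\label{def:fork}
Let \(\eta\) be an ordinal. A \textit{fork over \(\eta\)} consists of correct
ordinals \(\delta<\gamma\) and \(\delta_0<\gamma_0<\delta_1<\gamma_1\), all
greater than \(\eta\), together with elementary embeddings
\[
e:V_\gamma\to V_{\gamma_0}\quad\text{and}\quad i:V_\gamma\to V_{\gamma_1}
\]
such that \(e(\delta)=\delta_0\), \(i(\delta)=\delta_1\), and
\(e\restriction\eta=i\restriction\eta\).
\end{defn}

The embeddings \(e\) and \(i\) are allowed to move ordinals below \(\eta\). The
first half of the following proof is a version of the argument by which Asper\'o
\cite{Aspero} and Goldberg \cite{Goldberg} obtain weak forms of extendibility.

\begin{lma}\label{lma:fork}
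Suppose that for every limit ordinal \(\theta>\max(\eta,\omega)\), there is a
nontrivial elementary embedding \(j:V_\theta\to V_\theta\) with \(j(\eta)=\eta\)
and \(\crit(j)<\eta\). Then there is a fork over \(\eta\).
\end{lma}
\begin{proof}
For any ordinal \(\delta\), let \(\delta^*\) be the least correct ordinal above
\(\delta\). If \(\delta,\delta'>\eta\) are correct, a \textit{link from
\(\delta\) with target \(\delta'\)} is an elementary embedding
\(\pi:V_{\delta^*}\to V_{(\delta')^*}\) such that \(\pi(\eta)=\eta\) and
\(\pi(\delta)=\delta'\). The identity is a link from \(\delta\) with target
\(\delta\).

We claim that for some correct \(\delta>\eta\), the links from \(\delta\) have
arbitrarily large targets. Assume not. By recursion on \(\xi<\eta\), let
\(\beta_\xi\) be the least correct ordinal that is greater than \(\eta\) and
greater than the target of every link from any \(\beta_\zeta\) with
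\(\zeta<\xi\). The sequence
\[
F=\langle(\beta_\xi,\beta_\xi^*):\xi<\eta\rangle
\]
is definable from \(\eta\). By reflection, there is a limit ordinal
\(\theta>\max(\eta,\omega)\) such that \(F\) belongs to \(V_\theta\) and is
definable there from \(\eta\). Let \(j:V_\theta\to V_\theta\) be elementary with
\(j(\eta)=\eta\) and \(\kappa=\crit(j)<\eta\). Then \(j(F)=F\) and
\(\kappa<j(\kappa)<\eta\). It follows that \(j\restriction V_{\beta_\kappa^*}\)
is a link from \(\beta_\kappa\) with target \(\beta_{j(\kappa)}\). This
contradicts the definition of \(\beta_{j(\kappa)}\) and proves the claim.

Fix \(\delta\) as in the claim, and let \(\gamma=\delta^*\). Every link from
\(\delta\) extends some function \(p:\eta\to\eta\), and these functions form a
set. If for each \(p\) the links extending \(p\) had bounded targets, then by
Replacement the least such bounds would be bounded, contrary to the choice of
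\(\delta\). So fix \(p\) such that the links from \(\delta\) extending \(p\) have
arbitrarily large targets. Let \(e\) be one of these links, let \(\delta_0\) be
its target, and let \(\gamma_0=\delta_0^*\). Let \(i\) be another, with target
\(\delta_1>\gamma_0\), and let \(\gamma_1=\delta_1^*\).
\end{proof}

\subsection{A sequence of ultrafilters that encodes its own ranks}

The following proposition is the heart of the paper.

\begin{prp}\label{prp:main}
If there is a fork over \(\eta\), then some marked rank is rigid below \(\eta\).
\end{prp}
\begin{proof}
Fix a fork over \(\eta\), with notation as in Definition \ref{def:fork}. By
recursion on \(n<\omega\), define ordinals \(\xi_n<\gamma_0\) and ultrafilters
\(U_n\in\mathscr U(\delta)\) as follows:
\begin{align*}
\xi_0&=\delta_0,\\
U_n&=\{A\subseteq\delta:\xi_n\in i(A)\},\\
\xi_{n+1}&=e(|U_n|).
\end{align*}
To see that the recursion continues, suppose \(\xi_n<\gamma_0\). Then
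\(\xi_n<\delta_1=i(\delta)\), so \(U_n\) is an ultrafilter on \(\delta\), and it
is wellfounded by Lemma \ref{lma:derived}. Since \(R_\delta\in V_\gamma\), we
have \(|U_n|<\gamma\). Thus \(\xi_{n+1}\) is defined and less than \(\gamma_0\).

Let
\[
\vec U=\langle U_n:n<\omega\rangle
\quad\text{and}\quad
s=\langle\delta,|U_0|,|U_1|,|U_2|,\dots\rangle.
\]
Both sequences belong to \(V_\gamma\) because \(R_\delta\) does. We will show
that \((\gamma,s)\) is rigid below \(\eta\). Assume towards a contradiction that
\(j:V_\gamma\to V_\gamma\) is a nontrivial elementary embedding such that
\(j(s)=s\) and \(\crit(j)<\eta\).

For a limit ordinal \(\beta>\omega\) and an \(\omega\)-sequence \(\vec W\) of
ultrafilters on \(\beta\), let \(\mathcal K(\beta,\vec W)\) be the set of
nontrivial elementary embeddings \(x:V_\beta\to V_\beta\) such that
\[
\Fix(x)\in W_n\quad\text{for all }n<\omega.
\]
When this set is nonempty, let \(\mu(\beta,\vec W)\) be the least critical point
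of any of its members. These definitions are absolute between \(V\) and
\(V_\theta\) for every limit ordinal \(\theta>\beta\).

Since \(j\) fixes \(\delta\) and each \(|U_n|\), Lemma \ref{lma:fix} shows that
\(\Fix(j)\cap\delta\in U_n\) for all \(n\). Hence
\(j\restriction V_\delta\in\mathcal K(\delta,\vec U)\). Thus
\(\mu=\mu(\delta,\vec U)\) is defined, and \(\mu\leq\crit(j)<\eta\).

Fix \(x\in\mathcal K(\delta,\vec U)\) with \(\crit(x)=\mu\), and let \(k=i(x)\).
By the elementarity of \(i\), the map \(k\) is an elementary embedding from
\(V_{\delta_1}\) to itself with critical point \(i(\mu)\). Since \(e\) and \(i\)
agree below \(\eta\),
\begin{equation}\label{eq:crit}
\crit(k)=i(\mu)=e(\mu)=\mu(\delta_0,e(\vec U)).
\end{equation}
The last equality holds by the elementarity of \(e\).

For each \(n\), we have \(\Fix(x)\in U_n\), which means that
\(\xi_n\in i(\Fix(x))=\Fix(k)\). By \eqref{eq:rank}, \(e(U_n)\) belongs to
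\(\mathscr U(\delta_0)\) and has Ketonen rank \(e(|U_n|)=\xi_{n+1}\). So \(k\)
fixes both \(\delta_0=\xi_0\) and the Ketonen rank of \(e(U_n)\). Since
\(\delta_1\) is correct, Lemma \ref{lma:fix} applies to \(k\) and yields
\(k(e(U_n))=e(U_n)\). As this holds for every \(n\),
\[
k(e(\vec U))=e(\vec U).
\]

By \eqref{eq:crit}, the critical point of \(k\) is definable in \(V_{\delta_1}\)
from \(\delta_0\) and \(e(\vec U)\). Both parameters are fixed by \(k\), so \(k\)
fixes its critical point. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:below}
For every ordinal \(\eta\), some marked rank is rigid below \(\eta\).
\end{cor}
\begin{proof}
If the hypothesis of Lemma \ref{lma:fork} holds, apply Proposition
\ref{prp:main}. Otherwise it fails at some limit ordinal
\(\theta>\max(\eta,\omega)\), and then
\((\theta,\langle\eta,\eta,\eta,\dots\rangle)\) is rigid below \(\eta\).
\end{proof}

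\subsection{Rigid transitive sets}

\begin{thm}\label{thm:rigid}
For arbitrarily large ordinals \(\gamma\), there is a rigid marked rank
\((\gamma,s)\).
\end{thm}
\begin{proof}
Fix an ordinal \(\alpha\). We first find a marked rank \((\gamma,s)\) that is
rigid below \(\alpha+1\) and such that \(V_\kappa\nvDash\ZF\) whenever
\(\alpha<\kappa<\gamma\).

If there is no \(\kappa>\alpha\) with \(V_\kappa\vDash\ZF\), this is immediate
from Corollary \ref{cor:below}. Otherwise let \(\kappa\) be the least such
ordinal. Corollary \ref{cor:below} is a theorem of ZF, so \(V_\kappa\) satisfies
that some marked rank \((\gamma,s)\) is rigid below \(\alpha+1\). Every function
from \(V_\gamma\) to itself belongs to \(V_\kappa\), so \((\gamma,s)\) really is
rigid below \(\alpha+1\).

By Lemma \ref{lma:basic}, every nontrivial elementary
\(j:V_\gamma\to V_\gamma\) has critical point at most \(\alpha\), and therefore
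does not fix \(s\).
\end{proof}

To pass from marked ranks to transitive sets, we use a coding device from
\cite{BKW}.

\begin{thm}\label{thm:berkeley}
Every set belongs to a rigid transitive set. In particular, there are no Berkeley
cardinals.
\end{thm}
\begin{proof}
Given a set \(a\), let \((\gamma,s)\) be a rigid marked rank with
\(a\in V_\gamma\). Let \(t=\{s\}\times V_\gamma\) and \(M=V_\gamma\cup\{t\}\).
Since \(t\subseteq V_\gamma\), the set \(M\) is transitive. Since
\(t\notin V_\gamma\), the set \(t\) is the only element of \(M\) that belongs to
no element of \(M\).

Let \(j:M\to M\) be elementary. Then \(j(t)=t\), so \(j\) restricts to an
elementary embedding from \(V_\gamma=M\setminus\{t\}\) to itself. Moreover
\((j(s),0)=j((s,0))\in t\), so \(j(s)=s\). Therefore \(j\) is the identity.
\end{proof}

\section{Applications}

\subsection{Vop\v{e}nka's principle}

\textit{Vop\v{e}nka's principle for a signature \(\tau\)} is the scheme asserting
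that every proper class of \(\tau\)-structures, definable from parameters,
contains distinct \(M\) and \(N\) such that \(M\) elementarily embeds into \(N\).
In ZFC, one can reduce arbitrary signatures to finite ones using the fact that
every set carries a rigid binary relation \cite{VPH}. In ZF, Mohammd
\cite{Mohammd} has related restricted forms of the principle to Berkeley
cardinals.

\begin{thm}\label{thm:vopenka}
Vop\v{e}nka's principle for finite signatures implies Vop\v{e}nka's principle for
all signatures.
\end{thm}
\begin{proof}
Let \(\mathcal C\) be a proper class of \(\tau\)-structures. Fix a rigid marked
rank \((\gamma,s)\) such that \(\tau\) and all \(\tau\)-formulas belong to
\(V_\gamma\). For each \(M\in\mathcal C\) of rank greater than \(\gamma\), form
the structure
\[
\mathcal A_M=(V_{\rank(M)+\omega},\in,M,\gamma,s)
\]
with three distinguished elements. These structures form a proper class in a
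finite signature, so there are \(M\neq N\) and an elementary embedding
\(j:\mathcal A_M\to\mathcal A_N\). Then \(j\restriction V_\gamma\) is an
elementary embedding from \(V_\gamma\) to itself that fixes \(s\), so it is the
identity. Hence \(j\) fixes every \(\tau\)-formula. Since \(j(M)=N\), it follows
that \(j\) restricts to an elementary embedding of \(M\) into \(N\).
\end{proof}

\subsection{Embeddings of the universe}

Theorem \ref{thm:rigid} also restricts how Reinhardt embeddings can interact. For
example, the equation \(k\circ j=j\) has no solution with \(k\) nontrivial.

\begin{cor}[NBG]
Suppose \(j,k:V\to V\) are elementary embeddings and \(k\) fixes every ordinal in
the range of \(j\). Then \(k\) is the identity.
\end{cor}
\begin{proof}
Let \((\gamma,s)\) be a rigid marked rank. By elementarity, so is
\((j(\gamma),j(s))\). The embedding \(k\) fixes \(j(\gamma)\) and every term of
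\(j(s)\), so it is the identity on \(V_{j(\gamma)}\). By Theorem \ref{thm:rigid},
\(\gamma\) can be taken arbitrarily large.
\end{proof}

\section{Questions}\label{section:questions}

A cardinal \(\lambda\) is \textit{rank Berkeley} if for all
\(\alpha<\lambda\leq\beta\), there is an elementary \(j:V_\beta\to V_\beta\) with
\(\alpha<\crit(j)<\lambda\). A Reinhardt cardinal yields a rank Berkeley cardinal
\cite{Goldberg}. By coding ordinals into \(\beta\), one can require these
embeddings to fix any given finite set of ordinals
\cite[Remark 10]{AdkissonBenNeria}. A positive answer to the following question
would therefore refute Reinhardt cardinals in ZF.

\begin{qst}
Does Theorem \ref{thm:rigid} hold with a finite sequence of ordinals in place of
\(s\)?
\end{qst}

Our proof does not close off after finitely many steps. Let \(\mu_n\) be the least
critical point of an embedding \(x:V_\delta\to V_\delta\) with
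\(\Fix(x)\in U_0\cap\dots\cap U_n\). The argument of Proposition \ref{prp:main}
shows only that if \(\mu_{n+1}<\eta\), then \(\mu_n<\mu_{n+1}\).

\begin{qst}
Suppose \(\kappa\) is inaccessible. Must there be a set \(A\subseteq V_\kappa\)
such that \((V_\kappa,\in,A)\) has no nontrivial elementary self-embedding?
\end{qst}

A positive answer would refute totally Reinhardt cardinals. Theorem
\ref{thm:rigid} provides rigid marked ranks cofinally in \(\kappa\), but it gives
no way of choosing a cofinal sequence of them.

\begin{thebibliography}{99}

\bibitem{AdkissonBenNeria}
William Adkisson and Omer Ben-Neria.
On the strength of ultrafilters above choiceless large cardinals and their Prikry
forcings. arXiv:2511.07622, 2025.

\bibitem{Aspero}
David Asper\'o.
A short note on very large cardinals (without choice). Unpublished note.

\bibitem{BKW}
Joan Bagaria, Peter Koellner, and W. Hugh Woodin.
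Large cardinals beyond choice.
\textit{Bull. Symb. Log.}, 25(3):283--318, 2019.

\bibitem{Cutolo}
Raffaella Cutolo.
Berkeley cardinals and the structure of \(L(V_{\delta+1})\).
\textit{J. Symb. Log.}, 83(4):1457--1476, 2018.

\bibitem{CutoloDC}
Raffaella Cutolo.
The cofinality of the least Berkeley cardinal and the extent of dependent choice.
\textit{Math. Log. Q.}, 65(1), 2019.

\bibitem{Even}
Gabriel Goldberg.
Even ordinals and the Kunen inconsistency. arXiv:2006.01084, 2020.

\bibitem{Continuum}
Gabriel Goldberg.
Choiceless cardinals and the continuum problem. arXiv:2201.11557, 2022.

\bibitem{Goldberg}
Gabriel Goldberg.
Measurable cardinals and choiceless axioms.
\textit{Ann. Pure Appl. Logic}, 175, 2024. arXiv:2106.05916.

\bibitem{BlueGoldberg}
Gabriel Goldberg.
Consistency beyond the Kunen inconsistency.
Notes on joint work with Douglas Blue, June 2026.

\bibitem{Kunen}
Kenneth Kunen.
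Elementary embeddings and infinitary combinatorics.
\textit{J. Symb. Log.}, 36:407--413, 1971.

\bibitem{McCallum}
Rupert McCallum.
Inconsistency of Reinhardt cardinals with ZF. arXiv:2601.10231, 2026.

\bibitem{Mohammd}
Marwan Salam Mohammd.
Berkeley cardinals and Vop\v{e}nka's principle. arXiv:2404.10455, 2024.

\bibitem{Osinski}
Jonathan Osinski.
Compactness beyond choice and HOD. arXiv:2609.25291, 2026.

\bibitem{Suzuki}
Akira Suzuki.
No elementary embedding from \(V\) into \(V\) is definable from parameters.
\textit{J. Symb. Log.}, 64(4):1591--1594, 1999.

\bibitem{VPH}
Petr Vop\v{e}nka, Ale\v{s} Pultr, and Zden\v{e}k Hedrl\'in.
A rigid relation exists on any set.
\textit{Comment. Math. Univ. Carolinae}, 6:149--155, 1965.

\end{thebibliography}
\end{document}
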